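# Two equations for the cone over a space curve

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $C\subset\mathbb P^3_k$ be a nonsingular connected curve over an algebraically closed field of characteristic zero, with only finitely many quadrisecant lines. We show that its ideal $I$ in the power series ring $A=k[\![x_0,\dots,x_3]\!]$ is generated up to radical by two elements. Thus the cone over $C$ is formally a set-theoretic complete intersection at its vertex, and $H^2_I(A)$ has codepth two. This applies to the general rational curve of every degree, and to general embeddings of large degree of any curve.

## 1. Introduction

Three surfaces suffice to cut out any curve in $\mathbb P^3$ [Kn], [EE]. Whether two suffice for a connected curve is an old problem. The general obstructions that have been tried on it all come from the vertex of the cone over the curve. The first was Hartshorne's connectedness theorem [H1], which shows that the cone over a disconnected curve cannot be defined by two power series. The next, the nonvanishing of $H^i_I(A)$ for some $i>2$, gives nothing for connected curves [H2].

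This leaves the module $H^2_I(A)$. Hartshorne and Polini [HP1] found its simple $\mathcal D$-module components when $C$ is nonsingular. Hellus [He] showed that this module decides whether $I$ is generated up to radical by two elements. In [HP2], Hartshorne and Polini restated his criterion in terms of codepth, and drew from it necessary conditions whose failure would give a curve that is not a set-theoretic complete intersection.

The question behind this work is whether the vertex carries any obstruction other than connectedness. We show that it does not, for every nonsingular curve with finitely many quadrisecants in characteristic zero: there are two power series $F,G$ with $I=\sqrt{(F,G)}$ (Theorem 6.1). Here a *quadrisecant* is a line meeting the curve in at least four distinct points. There is no condition on the degree, the genus or the Rao module. Earlier results are discussed in Remark 6.4.

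We blow up one line of the cone, so that hypersurfaces become families of plane curves over a base of dimension two. We look for a hypersurface carrying a principal divisor supported on the cone and the exceptional locus. Section 3 contains a smoothing theorem for unions of hypersurfaces, with estimates that do not depend on the number of components. In Section 4 we apply it to a very large number of components and obtain a Cartier divisor of positive degree with the required support. The difficulty there comes from the trisecants, over which the blown-up cone is locally disconnected in codimension one. In Section 5 we add further components to make the divisor principal.

The result has two limitations. The equations are power series, which may be taken algebraic or convergent, but they are not homogeneous polynomials. So the problem in $\mathbb P^3$ itself is not settled. Also, we do not treat curves with infinitely many quadrisecants.

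## 2. The blow-up of a ruling

Until Section 6, $k$ is uncountable and algebraically closed of characteristic zero, and $C\subset\mathbb P^3$ is nonsingular, connected and not planar, with finitely many quadrisecants. Units in the complete local rings below have roots of all orders.

By Kaji's theorem [Ka], only finitely many tangent lines of such a curve meet it again. Project from a general point $P\in C$. The projection is then birational onto a plane curve $C'=V(f)$ of degree $d$, is unramified, and has at most two points in each fibre. The image $P'$ of $P$ is a nonsingular point. We call the singular points of $C'$ *special*. Each has two smooth branches, possibly tangent.

Take $P=(0:0:0:1)$ and $A=k[\![x_0,x_1,x_2,z]\!]$. The cone $Y=V(I)$ contains the line $\ell=V(x_0,x_1,x_2)$. Let $\mathcal X\to\operatorname{Spec}A$ be the blow-up of $\ell$, let $E$ be the exceptional divisor, and let $e$ denote a local equation of $E$, chosen among $x_0,x_1,x_2$. Put $\mathcal O(1)=\mathcal O(-E)$. The closed fibre is $\mathbb P^2$, with ideal $\mathfrak n=(e,z)$, and
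$$\mathfrak n^n/\mathfrak n^{n+1}=\bigoplus_{j=0}^n\mathcal O_{\mathbb P^2}(j).$$
We have $H^0(\mathcal O(n))=(x_0,x_1,x_2)^n$ for $n\ge0$, $H^1(\mathcal O(n))=0$ for all $n$, and $H^2(\mathcal O(n))=0$ for $n\ge-2$. At a closed point we always work in the completed local ring $(\mathcal O,\mathfrak m)$.

A *hypersurface of degree $n$* is a section of $\mathcal O(n)$, or its zero scheme, whose restriction to $\mathbb P^2$ is nonzero. This restriction is its *trace*.

Let $\tilde Y$ be the strict transform of $Y$ and $\mathcal I$ its ideal. In each chart let $\varphi$ be the rational function $z/e$ on $C$, and put $\zeta=z-e\varphi$.

- At a nonsingular point of $C'$ other than $P'$, we have $\mathcal I=(f,\zeta)$.
- At $P'$, the function $\varphi$ has a simple pole, and $\mathcal I=(f,\sigma\zeta)$ with $\sigma$ a local parameter of $C$.
- At a special point with branches $f_1,f_2$, we have $\mathcal I=(f_1,\zeta_1)(f_2,\zeta_2)$. We call the two components $Y_1,Y_2$. Since $\varphi$ takes different values on the two branches, $\zeta_1-\zeta_2$ is $e$ times a unit.

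**Definition 2.1.** An *adapted pair* $(S,D)$ is a hypersurface $S\supset\tilde Y$ with reduced trace, together with an effective Cartier divisor $D$ on $S$ with support $\tilde Y\cup(S\cap E)$. We require that at a general point of each component $\Delta$ of the trace, $D$ has equation $e^{c_\Delta}$, or $e^{c_\Delta}\zeta^m$ if $\Delta=C'$. The positive integers $c_\Delta$ are the *heights* of $D$.

For a point $p$ of the normalization of $\Delta$, divide a local equation of $D$ by this monomial and restrict to the branch at $p$. If $o_p$ is the order of the resulting function, then
$$\deg \mathcal O(D)|_\Delta=-c_\Delta\deg\Delta+\sum_p o_p. \tag{1}$$

**Lemma 2.2.** Let $\rho\in e^jk[\![x,y,e,\zeta]\!]$ with $j\ge1$. Then $xy-\rho=uv-\mu$, where $u\equiv x$ and $v\equiv y$ modulo $e^j$, and $\mu\in k[\![e,\zeta]\!]$. If $\rho\in e^j(x,g)$ with $g\in k[\![e,\zeta]\!]$, then $\mu\in(e^jg)$. Adding $\rho'\in(e^n)$ to $\rho$, with $n\ge1$, adds $\rho'(0,0,e,\zeta)$ to $\mu$ modulo $e^{n+1}$.

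*Proof.* This is the Morse lemma with parameters, $-\mu$ being the critical value in $x,y$. For the second statement, absorb the multiple of $x$ into $y$. ∎

We call $\mu$ the *smoothing parameter*. Away from $C'$ we use $z$ in place of $\zeta$.

## 3. Smoothing a union of hypersurfaces

Let $F_0,\dots,F_r$ be hypersurfaces of degrees $n_i$ whose product has reduced trace, with $F_0$ vanishing on $\tilde Y$. Put $\Gamma_{ij}=V(F_i,F_j)$. Assume that two traces meet only at special points, or at nodes of the total trace different from $P'$. We call the latter *ordinary points*.

Let $\theta\in A$ be a section of $\mathcal O(k_0)$, with $k_0\ge1$. Locally $\theta=e^{k_0}\vartheta$, and we assume that $\vartheta$ is a unit at the ordinary points. Fix $N\geq1$, and suppose that $\beta\ge1$ satisfies the following for distinct $i,j,l$.

**(S1)** At each special point, $\theta$ is a nonzerodivisor modulo $(F_i,F_j)$, and $\theta^\beta$ lies in $(F_i,F_j,F_l)$ and in $(F_i,F_j)+\mathcal I^N$.

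**(S2)** $\theta^\beta$ kills the cokernel of $H^0(\mathcal I^N(n_i+n_j))\to H^0(\mathcal I^N\mathcal O_{\Gamma_{ij}}(n_i+n_j))$.

**(S3)** At each special point, $\Gamma_{ij}\setminus V(\theta)$ is given as a disjoint union of *pieces* $Z$, whose idempotents lie in $\theta^{-\beta}\mathcal O/(F_i,F_j)$.

Take $K\ge10\beta$ and put $\xi=\theta^K$. At a special point, for those $F_i$ that pass through it, define
$$B_{ij}=\mathcal O\Big\langle \frac{F_i}{\xi},\frac{F_j}{\xi}\Big\rangle,\qquad B_i=\mathcal O\Big\langle \frac{F_i}{\xi^2},\frac{\xi}{F_l}\ (l\ne i)\Big\rangle,\qquad B_{i|j}=\mathcal O\Big\langle \frac{F_i}{\xi^2},\frac{F_j}{\xi},\frac{\xi}{F_j}\Big\rangle .$$
The brackets denote the $\theta$-adic completion of the ring generated. By (S1), $\theta^\beta/F_l\in B_{ij}$ for $l\ne i,j$. Hence $B_i$ and $B_{ij}$ both map to $B_{i|j}$.

By Hensel's lemma, the idempotent of a piece $Z$ lifts to an idempotent $\iota_Z\in\theta^{-\beta}B_{ij}$. Put $B_Z=\iota_ZB_{ij}$. In $\iota_ZB_{i|j}[1/\theta]$ we write $x\sim y$ if $x\in y(1+\theta^{2\beta}B_{i|j})$.

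**Theorem 3.1.** Suppose that at each ordinary point $q\in\Gamma_{ij}$ we are given $\mu_q\in\theta^{10K}\mathcal I^N\mathcal O_{\Gamma_{ij}}$. Suppose that at each special point we are given $G_i\in B_i[1/\theta]$ satisfying the following condition.

**(M)** For each piece $Z$ of $\Gamma_{ij}$, $i<j$, there are an integer $s>0$ and units $g,h$ of $B_Z[1/\theta]$, with $h\in\theta^{10K}B_Z$, such that
$$G_i\sim g\,(h/F_j)^s\ \text{ over } B_{i|j},\qquad G_j\sim g\,F_i^{\,s}\ \text{ over } B_{j|i}.$$

Then there is a hypersurface
$$F=\prod_lF_l-\sum_{i<j}H_{ij}\prod_{l\ne i,j}F_l,\qquad H_{ij}\in\theta^{4K}H^0(\mathcal I^N(n_i+n_j)),$$
with smoothing parameter $\mu_q$ at each ordinary point, and with the following property at each special point. There is $G\in(\mathcal O/F)[1/\theta]$ that is a unit in each $(B_{ij}/F)[1/\theta]$ and lies in $G_i(1+\theta B_i)$ in each $(B_i/F)[1/\theta]$.

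*Proof.* Write $F^{(ij)}=F/\prod_{l\ne i,j}F_l$ and $F^{(i)}=F/\prod_{l\ne i}F_l$. For any $F$ of the stated form, $F^{(i)}/\xi^2\equiv F_i/\xi^2$ modulo $\theta B_i$. Smoothing parameters are those of $F^{(ij)}$.

Combine the pieces, so that $s$ becomes a locally constant exponent. Then (M) reads $G_i=\epsilon_{i|j}\,g(h/F_j)^s$ and $G_j=\epsilon_{j|i}\,gF_i^s$, with each $\epsilon\equiv1$ modulo $\theta$. Besides the $H_{ij}$, we seek at each special point elements
$$\omega_i\in1+\theta B_i,\quad \omega_{ij}\in1+\theta B_{ij},\quad \gamma_{ij}\in1+\theta\mathcal O,\quad u\in F_i+\theta^{4K}B_{ij},\quad v\in F_j+\theta^{4K}B_{ij}$$
such that
$$F^{(ij)}=uv-\gamma_{ij}^{1/s}h, \tag{2}$$
$$\omega_i\,\epsilon_{i|j}\,(v/F_j)^s=\omega_{ij}\gamma_{ij},\qquad \omega_j\,\epsilon_{j|i}\,(F_i/u)^s=\omega_{ij}. \tag{3}$$
The equations (3) are to hold in $B_{i|j}/(F^{(i)}/\xi^2)$ and $B_{j|i}/(F^{(j)}/\xi^2)$ respectively.

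Assume that (3) holds modulo $\theta^n$, and that (2) and the conditions at the ordinary points hold modulo $\theta^{5K+n}$. For $n=1$ this is so with $H_{ij}=0$, $u=F_i$, $v=F_j$, and the other unknowns equal to $1$.

We first improve (3). Modulo $\theta$ and $F_i/\xi^2$, the ring $B_{i|j}$ is spanned over $\mathcal O$ by the integral powers of $F_j/\xi$. Expand the errors, divided by $\theta^n$, in these powers.

- Negative powers are removed by changing $\omega_i$. This does not affect $B_{i|l}$ for $l\ne j$, where $\xi/F_j$ is divisible by $\theta$.
- Positive powers are removed by changing $\omega_{ij}$. This does not affect $B_{j|i}$, where $F_j/\xi$ is divisible by $\theta$.
- The two constant terms belonging to $\{i,j\}$ are removed by changing $\omega_{ij}$ and $\gamma_{ij}$.

Now (3) holds modulo $\theta^{n+1}$. Since $h\in\theta^{10K-\beta}B_{ij}$, equation (2) still holds modulo $\theta^{5K+n}$.

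Next write the error in (2) as $\theta^{5K+n}(r_0+r_1F_i/\xi+r_2F_j/\xi)$, with $r_0\in\mathcal O$. The last two terms are removed by changing $v$ and $u$ by multiples of $\theta^{4K+n}$. The errors at the ordinary points lie in $\theta^{5K+n}\mathcal I^N\mathcal O_{\Gamma_{ij}}$, by Lemma 2.2. By (S1) and (S2), one element of $\theta^{5K+n-2\beta}H^0(\mathcal I^N(n_i+n_j))$ restricts to all the remaining errors on $\Gamma_{ij}$. We correct $H_{ij}$ by this element.

At a special point the correction differs from $\theta^{5K+n}r_0$ by an element of $\theta^{5K+n-2\beta}(F_i,F_j)$. It enters equation (2) for any other pair with a factor divisible by $\theta^{K-\beta}$. Both effects vanish modulo $\theta^{5K+n+1}$, and Lemma 2.2 gives the same at the ordinary points. None of these changes affects (3) modulo $\theta^{n+1}$. So the process converges.

Finally, let $U_i$ and $U_{ij}$ be the rational subsets of the adic spectrum of $(\mathcal O/F)[1/\theta]$ defined by $B_i$ and $B_{ij}$. They form a cover. Indeed, at a point outside all $U_{ij}$ we have $|F_l|>|\xi|$ for all but one index $i$, and then $F=0$ gives $|F_i|\le|\xi^2|$. The only nonempty intersections are those defined by the $B_{i|j}$.

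By (2), the function $\omega_{ij}gu^s$ is a unit on $U_{ij}$. By (2) and (3), it agrees with $\omega_iG_i$ and $\omega_jG_j$ on the intersections. The structure presheaf of a complete Tate ring with a Noetherian ring of definition is a sheaf [Hu, 2.2]. So these functions glue to the required $G$. ∎

**Remark 3.2.** The number $r$ plays no part in the estimates. This is what we will use: the number of hypersurfaces will be chosen after $K$.

## 4. Divisors of positive degree

**Theorem 4.1.** There is an adapted pair $(S,D)$ such that $\mathcal O(D)$ has positive degree on every component of the trace of $S$.

We construct the hypersurfaces $F_i$ in Propositions 4.2 and 4.3, choose exponents in Lemma 4.4, and verify (M) in Proposition 4.5.

Let $\mathfrak c$ be the ideal on $\mathbb P^2$ that equals $(f_1,f_2)$ at each special point, and let $\delta$ be its colength. Let $R=V(g)$ be a general curve of large degree with $g\in\mathfrak c$. It is nonsingular. Outside the special points it meets $C'$ transversally in $\nu\ge1$ points, all different from $P'$. Put $N=2\nu+32\delta+3$.

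**Proposition 4.2.** There is a hypersurface $F_0$ containing $\tilde Y$, with trace $fg$, and with the following local forms.

1. At each of the $\nu$ points, $F_0=xy+\zeta^{2\nu}$, where $x,y,e,\zeta$ are coordinates and $\mathcal I=(x,\zeta)$.
2. At each special point, $F_0=Xb-Ua$, where $Y_1$ and $Y_2$ have ideals $(X,\zeta_1)$ and $(U,\zeta_2)$, and
$$w=X-U,\qquad a=(\zeta_1+X)^N+\alpha Xw,\qquad b=2(\zeta_2+U)^N+(\alpha+\rho)Uw .$$
Here $\rho$ is a unit and $\alpha\in k$ is general.

*Proof.* The expression in (2) equals $2X(\zeta_2+U)^N-U(\zeta_1+X)^N+\rho XUw$, which does not involve $\alpha$. Modulo $\mathfrak n$ it is
$$XU\big(X(\rho-X^{N-2})-U(\rho-2U^{N-2})\big).$$
Since $g$ is a combination of $f_1,f_2$ with unit coefficients, Hensel's lemma writes $fg$ in this form, with $X,U$ unit multiples of $f_1,f_2$.

Suppose that $F_0$ and the local data have been found modulo $\mathfrak n^n$. The ideal $\mathcal I$ is homogeneous in $e,z$. Let $\mathcal I_n\subset\mathcal E=\mathfrak n^n/\mathfrak n^{n+1}$ be its part of degree $n$. The errors lie in the stalks of $\mathcal I_n$ at the points of $C'\cap R$.

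Let $\mathcal K\subset\mathcal I_n/f\mathcal E$ be the subsheaf generated at the special points by multiples of $f_2\zeta_1$ and $f_1\zeta_2$, and equal to $\mathcal I_n/f\mathcal E$ elsewhere. If $H$ is the pullback of a line to $C$ and $\Sigma$ is the conductor divisor, then
$$\mathcal K\cong\bigoplus_{j=0}^{n-1}\mathcal O_C(jH-P-\Sigma).$$
As $K_C=(d-3)H-\Sigma$, we get $H^1(\mathcal K(d))=0$. Hence, after changing $F_0$ by a global section of $\mathcal I_n(d+\deg g)$, we may assume that the errors lie in $g\mathcal K$ modulo $f\mathcal E$.

At the points in (1), these errors are removed by changing $x$ and $y$. At a special point, the derivatives of the local form with respect to $X$ and $U$ are, modulo $\mathfrak n$,
$$U\big(\rho(2X-U)+\cdots\big)\qquad\text{and}\qquad X\big(\rho(X-2U)+\cdots\big),$$
where the dots lie in $\mathfrak c^2$. So by changing $X$ and $U$ by multiples of $\zeta_1$ and $\zeta_2$ respectively, we move the error into $f\mathcal E$. Since $\deg g$ is large, adding a global multiple of $f$ to $F_0$ moves it into $f\mathfrak c\mathcal E$. This multiple is absorbed by $y$ at the points in (1). The remaining error is removed by multiplying $X$ and $U$ by units. Now pass to the limit. ∎

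The traces of $a$ and $b$ are $X(X^{N-1}+\alpha w)$ and $U(2U^{N-1}+(\alpha+\rho)w)$. For general $\alpha$ they have no common factor. Modulo $w$, the elements $\zeta_1+X$ and $\zeta_2+U$ differ by $e$ times a unit, so
$$e^{2N}\in(a,b,w). \tag{4}$$
This relation is the reason for the choice of $a$ and $b$.

Choose a general section $\theta=e^{k_0}\vartheta$, with $k_0$ large, such that at each special point
$$\vartheta\equiv XUw+a+2b\pmod{\mathfrak m\cdot(a,b,XUw)}.$$
Then $\theta$ does not vanish identically on $Y_1$ or $Y_2$, and $V(a,b,\theta)$ has dimension one.

At a special point we now define *sheets* $F_1,\dots,F_r$. The sheet $F_1$ has type $0$, and each of the others has type $1$ or $2$. Put
$$a_i=a-\lambda_i\eta_iX,\qquad b_i=b-\lambda_i\eta_iU,$$
with constants $\lambda_i,\kappa_i$ and the following further notation.

| type | $\eta_i$ | $F_i^\circ$ | $q_i$ | $\pi_i$ |
|---|---|---|---|---|
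| 0 | $0$ | $a-b$ | $b$ | $w$ |
| 1 | $\theta^{10}$ | $a_i-\kappa_ib_i^2$ | $b_i$ | $X-\kappa_iUb_i$ |
| 2 | $\theta^{100}$ | $b_i-\kappa_ia_i^2$ | $a_i$ | $U-\kappa_iXa_i$ |

Since $F_0=Xb_i-Ua_i$, we have $F_0\equiv\pm q_i\pi_i$ modulo $F_i^\circ$. The traces of $F_0$ and $F_i^\circ$ have no common factor. For type $0$ this follows from that congruence, and for the other types it holds for general $\kappa_i$.

Let $F_i$ be a general hypersurface of a fixed large degree such that, at the given special point,
$$F_i\equiv F_i^\circ\pmod{(F_0,F_i^\circ)(a,b)^2}.$$
Then $F_i$ is a unit multiple of $F_i^\circ$ modulo $F_0$, and $F_0$ is a unit multiple of $q_i\pi_i$ modulo $F_i$.

We do this at every special point, with the same sequence of types. By Bertini's theorem, the trace of a sheet is nonsingular away from its own special point and avoids the others, and all the remaining intersections are ordinary points. In local statements the indices refer to the sheets of the special point in question.

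The pieces of $\Gamma_{0i}$ are
$$\Lambda_i=V(a_i,b_i)\qquad\text{and}\qquad\Pi_i=V(F_i^\circ,\pi_i).$$
We further divide $\Pi_1$ into its $N$ components $w=0$, $\zeta_1+X=\omega(\zeta_2+U)$, with $\omega^N=2$. The intersection of two sheets is taken as a single piece. From the definitions, $\vartheta$ equals up to a unit
$$XUw\ \text{ on }\Lambda_i,\qquad q_i\ \text{ on }\Pi_i. \tag{5}$$
On $\Lambda_i$, the element $w$ divides $e^{2N}$ by (4). On each component of $\Pi_1$, the element $b$ is $e^N$ times a unit.

All data chosen before the sheets are defined over a countable algebraically closed subfield. We take the finitely many parameters of all the sheets to be algebraically independent over it. Call a quantity *bounded* if it has a bound depending neither on $r$, nor on the sequence of types, nor on $K$.

**Proposition 4.3.** Conditions (S1)–(S3) hold with $\beta$ bounded. Moreover $(a,b)^2\subset(F_i,F_j,\theta^{10})$ for any two sheets at a special point.

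*Proof.* Write $(a',b',X')$ for $(a-b,b,w)$, $(a,b,X)$ or $(b,a,U)$, according as the type is $0$, $1$ or $2$. With $\kappa_1=0$,
$$F_i\equiv a'-\lambda_i\eta_iX'-\kappa_ib'^2\pmod{\eta_i(a,b,\eta_i)+(a,b)^3}. \tag{6}$$
The last assertion follows by Nakayama's lemma. For two sheets of the same type it holds with $\eta_i$ in place of $\theta^{10}$. Together with (5), this shows that $\Gamma_{ij}\cap V(\theta)$ has dimension one. Hence $\theta$ is a nonzerodivisor on $\Gamma_{ij}$.

Suppose that three of the $F_i$ vanish on an arc through the special point on which $\theta\neq0$. Normalize its valuation by $v(\theta)=1$. Then $\mu=\min(v(a),v(b))\ge5$, so $X,U,w$ have values at most $1$. There are three cases.

*One of the three is $F_0$.* Then $(a,b)=\tau(X,U)$ with $v(\tau)\ge4$, and $F_i=0$ forces $\tau=\lambda_i\eta_i$. This cannot hold for two indices.

*They are sheets, and two have the same type.* By (6), $v(b'^2)=v(\eta_iX')\le v(a')$. So $\mu$ lies in $[5,5.5]$ or $[50,50.5]$. A third sheet of that type is excluded, because three vectors $(1,\lambda_i,\kappa_i)$ are independent. For a third sheet of another type, its term $a'$ has value $\mu$, and its term $\eta X'$ has value in $[10,11]\cup[100,101]\cup\{\infty\}$. So its equation has a unique term of least value, which is impossible.

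*They are sheets of three different types.* Types $0$ and $2$ give $v(a-b)\ge3\mu$ and $v(b)\ge\min(100,2\mu)$. So $\mu\ge100$, whereas type $1$ gives $v(a)\le11$.

Thus triple intersections lie in $V(\theta)$. On $Y_1$ we have $X=a_i=0$, so $Y_1\cap V(F_i)\subset\Lambda_i\cap V(X)\subset V(\theta)$. The same holds for $Y_2$. The pieces are disjoint outside $V(\theta)$ by (5). The cokernel in (S2) is a finite $A$-module supported on $\ell\subset V(\theta)$.

So some $\beta$ works for each choice of at most three sheets. Two such choices with the same types and special points are conjugate under an automorphism of $k$ fixing our countable subfield. Hence $\beta$ is bounded. ∎

The last argument bounds any quantity that involves only a bounded number of sheets. We use it without further comment.

For $0<l<i$, put $o_{li}=2$ if the indices $l,i$ have the same type, and $o_{li}=1$ otherwise.

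**Lemma 4.4.** Given an integer $L\geq10$, there are $r$, a sequence of types, and positive integers $m,\varepsilon,c_0$ and $s_i,t_i,c_i$ $(1\le i\le r)$ with the following properties, where $s_0=\varepsilon$ and $T_i=s_i+t_i$.

**(a)** $t_1=2\varepsilon$, and the sum of the $t_i$ over each of the types $1,2$ is $m/N-\varepsilon$.

**(b)** $s_i$ divides $s_{i-1}$ and $t_i$, and $L\,i\,s_i\le s_{i-1}$.

**(c)** For $1\le i<j$, either $t_j\le s_i$, or $i,j$ have the same type and $t_j\le t_i+(2i+1)s_i$.

**(d)** $T_1$ divides $c_0-c_1+2Nt_1$. For $i>1$, $T_i$ divides $c_0-c_i$, and
$$\varepsilon-3s_i-\sum_{0<l<i}o_{li}(s_l+s_i)=k_iT_i\quad\text{with an integer }k_i\ge L.$$

**(e)** $c_1\ge\dots\ge c_r$, $\;Lc_i\le T_i$ for $i\ge1$, $\;c_0-c_1\ge L\varepsilon$, and $Lc_0\le m$.

*Proof.* The conditions are homogeneous. So we work with rational numbers, take $m=N$, and clear denominators at the end. We construct the numbers $l_i=c_0-c_i$ in place of the $c_i$.

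Let $\varepsilon$ be the reciprocal of a large integer, and let $\varepsilon/s_1$ be a large even integer. Choose $l_1\in[L\varepsilon,(L+3)\varepsilon]$ satisfying (d). Give the index $2$ type $2$, with $t_2=s_2$ and with $s_1/s_2$ large and even. Let $l_2$ be the least multiple of $T_2$ that is at least $l_1$.

We add a block of indices of type $1$, of odd length, and then a block of type $2$. Suppose that the indices up to $n$ are done, with $s_{n-1}/s_n$ even. We construct the next block $n+1,\dots,n'$. The equation in (d) becomes
$$k_iT_i=\Delta-2\sum_{n<j<i}s_j-d_is_i. \tag{7}$$
Here $\Delta$ is a positive odd multiple of $s_n$, and $d_i=3+\sum_{0<l<i}o_{li}$ is odd and at most $2i+1$. By (a), the $t_i$ of the block must have a prescribed sum $\Theta$, a positive multiple of $s_n$.

*The quotients.* Let $p$ be the odd part of the denominator of $\Theta/\Delta$, and let $h$ be large. We write
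$$\Theta/\Delta=\sum_{n<i<n'}1/k_i,\qquad 2^h=k_{n+1}\le\dots\le k_{n'-1},$$
where each $k_i$ is $2^j$ or $2^jp$ with $j\ge h$, and, if $p>1$, no two consecutive $k_i$ are divisible by $p$.

To do this, take $J\gg h$ and subtract a fraction $u/(2^Jp)$, with $0\le u<p$, so as to leave a dyadic number. Expand $u$ in base $2$. Write the dyadic number as a sum of terms $2^{-j}$, using every $j$ from $h$ to a large bound at least once. Splitting the smallest term in two adjusts the parity of the length.

*The ratios.* Put $K_i=(\Delta-2\sum_{n<j<i}s_j)/s_i$. Then (7) says that $T_i/s_i=(K_i-d_i)/k_i$, and we have $K_{i+1}=(K_i-2)\,s_i/s_{i+1}$. Put $M=p\,(\Delta/s_n)\prod_{n<i<n'} k_i$. Fix a class for $K_{n+1}$ modulo $M$ with
$$K_{n+1}\equiv d_{n+1}\pmod{2^h},\qquad K_{n+1}\equiv0\pmod{p\Delta/s_n}.$$
For $n+1<i<n'$, choose successively large integers $s_{i-1}/s_i$ so that $K_i\equiv d_i$ modulo $k_i$, and so that $p\mid K_i$ whenever $p\nmid k_i$. This is possible because $K_{i-1}-2$ is odd, and is prime to $p$ when $p\mid k_i$.

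*The last index.* Put $\tau=s_{n'-1}$. Then $s_i=\phi_i\tau$ for $n<i<n'$, with fixed integers $\phi_i$, and $\Delta/\tau=K_{n+1}\phi_{n+1}$. Define these $t_i$ by (7). Their sum is $\Theta-\gamma\tau$, with $\gamma>0$ independent of $\tau$. The number $\gamma$ is an integer, since $\tau$ divides $\Theta$ and the $t_i$ whenever $K_{n+1}$ is in the chosen class. Set
$$t_{n'}=\gamma\tau,\qquad s_{n'}=\tau/B,\qquad k_{n'}=\psi B-d_{n'},$$
where $B$ is a large even multiple of $M\phi_{n+1}$ and $\psi$ is an integer. For $i=n'$, equation (7) becomes
$$K_{n+1}\phi_{n+1}=\psi(\gamma B+1)-d_{n'}\gamma+2\sum\phi_i .$$
There are arbitrarily large $\psi$ for which this puts $K_{n+1}$ in the chosen class. Thus $\tau$ can be made arbitrarily small.

As $\tau\to0$ we have $t_i\to\Delta/k_i\le\Delta/2^h$ for $n<i<n'$. If $k_i=k_j$ with $i<j<n'$, then (7) gives $t_j\le t_i+d_is_i$. This proves (a), (b) and (c).

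*The heights.* Let $\chi\in2^{-h}\mathbb Z$ be least with $\chi\Delta>l_n$. Put $l_i=\chi k_iT_i$ for $n<i<n'$. By (7) these numbers increase, and they tend to $\chi\Delta$ as $\tau\to0$. Let $l_{n'}$ be the least multiple of $T_{n'}$ that is at least $l_{n'-1}$. Taking first $h$ large and then $\tau$ small, we keep $0\le l_{n'}-l_i<T_i/L$ for all $i\le n'$. After the second block, take $c_0$ slightly larger than $l_r$. Then $c_0\le(L+4)\varepsilon$, and (e) follows because $\varepsilon$ is small. ∎

At every special point we now put
$$G_0=e^{c_0}\Big(\frac{ab}{F_1^2}\Big)^{\varepsilon}\prod_{\text{type }1}\Big(\frac{a_l}{F_l}\Big)^{t_l}\prod_{\text{type }2}\Big(\frac{b_l}{F_l}\Big)^{t_l}\prod_{l>0}F_l^{-s_l},$$
$$G_i=e^{c_i}\,\pi_i^{t_i}\,(F_0\cdots F_{i-1})^{s_i}\prod_{l>i}F_l^{-s_l}\qquad(i>0).$$

**Proposition 4.5.** If $K$ is large, and then $L$ is large, these functions satisfy (M).

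*Proof.* Call an element of $\mathcal O$ *tame* on a piece $Z\subset\Gamma_{ij}$ if it divides a bounded power of $\theta$ on $Z$. We enlarge $\beta$ to cover these powers. The ideal of $Z$ maps into $\theta^{K-3\beta}B_Z$. So for $K$ large, tame elements are units of $B_Z[1/\theta]$. Also, an identity on $Z$ among a bounded number of them holds in $B_Z$ up to a factor in $1+\theta^{2\beta}B_Z$. Such factors, like the units of $\mathcal O$, have roots of all orders.

The $F_l$ with $l\ne i,j$ are tame. On $V(F_0)$, the elements $a_l,b_l$ vanish only on $\tilde Y\cup\Lambda_l$, and they are tame on the pieces of $V(F_0)$ other than $\Lambda_l$. On $V(F_i)$, the element $\pi_i$ is tame except on $\Pi_i$. For these exceptions we use the following congruences, valid up to units:
$$\pi_ia_i\equiv XF_i,\quad \pi_ib_i\equiv UF_i\pmod{F_0},\qquad q_i\pi_i\equiv F_0\pmod{F_i}.$$

It follows that $G_i\sim g_iF_j^{-s}$ and $G_j\sim g_jF_i^{s}$ for $i<j$, where $g_i,g_j$ are Laurent monomials in tame elements. Here $s=T_j$ on $\Pi_j$, and $s=s_j$ on the other pieces. The lower bound needed for $K$ does not depend on the exponents. It remains to find an $s$-th root of $g_i/g_j$ in $\theta^{10K}B_Z$.

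*Two sheets.* Here
$$g_i/g_j=e^{c_i-c_j}\,\pi_i^{t_i}\pi_j^{-t_j}\,(F_0\cdots F_{i-1})^{s_i}\prod_{i<l<j}F_l^{-s_l}\prod_{l<j,\ l\ne i}F_l^{-s_j}.$$
By (b) and (d), all exponents are divisible by $s_j$. Let $h$ be the monomial obtained by dividing them by $s_j$.

By Proposition 4.3, the ring $B'=B_Z[a/\theta^5,b/\theta^5]$ lies in $\theta^{-5}B_Z$. In $B'$, every $F_l$ is divisible by $\theta^5$. Also $\pi_l$ is a unit times $w$, $X$ or $U$, according to its type, and so divides $\theta$. Using (c) and then (b), we find that $h$ is divisible in $B'$ by $\theta$ to the power
$$\frac1{s_j}\Big(5is_i-(2i+1)s_i-\beta\big(js_j+\textstyle\sum_{l>i}s_l\big)\Big)\ge\frac{s_i}{s_j}\ge L .$$

*The piece $\Lambda_i$.* Modulo $F_0$ and up to units, the quotients $a_l/F_l$ and $b_l/F_l$ in $G_0$ are $X/\pi_l$ and $U/\pi_l$. These are units on $\Lambda_i$. So, up to a unit,
$$g_0/g_i=e^{c_0-c_i}\,(XU/w^2)^{\varepsilon}\,\pi_i^{-t_i}\prod_{0<l<i}F_l^{-s_l-s_i}.$$
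All exponents are divisible by $s_i$. Recall that $w$ divides $e^{2N}$ here, and that $c_0-c_i\ge(k_0+10N)\varepsilon$. By (5), the product of the first two factors is divisible by $\theta^\varepsilon w^{2\varepsilon}$. The third factor is $w^{-2\varepsilon}$ if $i=1$, and costs at most $\theta^{s_1}$ if $i>1$. The last factor costs at most $\theta^{3\beta s_1}$. As $s_1\le\varepsilon/L$, the root is divisible by $\theta^{\lfloor L/2\rfloor}$.

*The piece $\Pi_i$, for $i>1$.* Take $i$ of type $1$; type $2$ is symmetric. On $\Pi_i$, up to units, every $b_l$ equals $q_i$ and every $a_l$ equals $q_i^2$. For $l\ne 0,i$, the element $F_l$ equals $q_i^2$ if $l$ has type $1$, and $q_i$ otherwise. So, up to a unit,
$$g_0/g_i=e^{c_0-c_i}\,q_i^{\,\varepsilon+3t_i-\sum_{0<l<i}o_{li}(s_l+s_i)}=\big(e^{(c_0-c_i)/T_i}\,q_i^{\,k_i+3}\big)^{T_i}.$$
Both inner exponents are integers, and both are at least $L/3$. By (5), $\theta$ is $e^{k_0}q_i$ times a unit.

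*The components of $\Pi_1$.* Up to units, $g_0/g_1=e^{c_0-c_1}b^{2t_1}=e^{c_0-c_1+2Nt_1}$ and $\theta=e^{k_0+N}$. By (d) and (e), there is a $T_1$-th root divisible by $e^{\lfloor L/3\rfloor}$.

In each case the root lies in $\theta^{10K}B_Z$ once $L$ is large. ∎

*Proof of Theorem 4.1.* Fix $K$, then $L$, and then the data of Lemma 4.4. We may multiply $m,\varepsilon$ and all the $s_i,t_i,c_i$ by a large multiple of $2\nu$.

Consider an ordinary point between hypersurfaces with heights $c_i\ge c_j$. Put $\mu_q=0$ if $c_i=c_j$. Otherwise put $\mu_q=e^{c_i-c_j}$, multiplied by $\zeta^m$ if the point is on $C'$. Let $S=V(F)$ be given by Theorem 3.1. Let $D\subset S$ be the subscheme without embedded components that has multiplicity $m$ along $\tilde Y$ and is defined by $e^{c_i}$ at the generic points of $V(e,F_i)$.

*$D$ is Cartier.* At an ordinary point its equation is $e^{c_j}u$, with $u$ as in Lemma 2.2, or $e^{c_j}$ if $c_i=c_j$. At the $\nu$ points of Proposition 4.2 we have $(F,x)=(x,\zeta^{2\nu})$, so its equation is $e^{c_0}x^{m/2\nu}$. At the other non-special points $S$ is regular.

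At a special point we claim that its equation is $G$. First invert $\theta$. On $U_{ij}$, the function $G$ is a unit. It is also a unit on $U_i$ for $i>0$, since $\pi_i$ divides $F_0$ modulo $F_i$.

On $U_0$ we must find the zeros of the $a_l$ and $b_l$. We have $\mathcal I^N\subset(X,a_l)=(X,\zeta_1^N)$. So modulo $a_l$, the element $F^{(0)}$ is a unit times $X(b_l+y)$, with $y\in\xi^3B_0$. Since $b_l$ divides $F_l$ modulo $a_l$, and $F_l$ divides $\xi$, the factor $b_l+y$ is invertible there. Hence $a_l$ cuts out $NY_1$ on $U_0$. Likewise $b_l$ cuts out $NY_2$. By (a), the divisor of $G$ outside $V(\theta)$ is $m(Y_1+Y_2)$.

Next, a prime of height one in $\mathcal O/F$ that contains $\theta$ contains exactly one $F_i$. If $i>0$, it does not contain $\pi_i$. If $i=0$, it contains no $a_l$ or $b_l$, because $V(\theta,F_0,ab)$ has dimension one. So $G$ is $e^{c_i}$ times a unit at this prime. As $\mathcal O/F$ is Cohen–Macaulay, $G$ is regular and defines $D$.

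*The degrees.* We use (1). Each ordinary point contributes $0$ or $\pm1$, which is negligible after the rescaling. Along a branch of the trace of $F_i$ at a special point, we may replace $G$ by $G_i$.

Every component of the trace of a sheet $F_i$ passes through its special point, because that trace is nonsingular elsewhere. A branch there contributes at least $T_i$, minus a bounded multiple of $\sum_{l>i}s_l\le T_i/L$. The first term of (1) is a bounded multiple of $c_i\le T_i/L$. So the degree is positive.

On $R$, each of the $\nu$ points contributes $m/2\nu$. At a special point, $a/b=X/U$ is a unit on $R$. So the factors of types $1$ and $2$ in $G_0$ have order zero. The other terms are bounded multiples of $c_0$, $\varepsilon$ and $\sum_{l>0} s_l$. So the degree is $m/2+O(m/L)$.

On $C'$, the point $P'$ contributes $m$, and the $\nu$ points contribute $-m/2$ in all. Consider the branch $X=0$ at a special point, and let $\iota$ be the order of $U$ on it. Then $b$ has order $2\iota$. At the generic point of the branch, $F=0$ gives $X\in a\,(U/b+(\theta))$. Substituting in the definition of $a$, we find that $\zeta_1^N/a_l$ restricts to $1-\alpha Uw/b$, which has order zero.

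Thus the factors of type $1$ contribute $-4\iota t_l$ each, and those of type $2$ contribute nothing. The other branch is symmetric, and the sum of $\iota$ over the special points is $\delta$. So the degree on $C'$ is at least
$$m-\frac m2-\frac{8\delta m}{N}-O(m/L)\ge\frac m4-O(m/L).$$
All these degrees are positive for $L$ large. ∎

## 5. Principal divisors

**Theorem 5.1.** There is an adapted pair $(S,D)$ with $D$ principal.

The proof uses two lemmas. For the first, let $(S,D)$ be an adapted pair and put $S_0=S$. Let $S_1,\dots,S_r$ be hypersurfaces with nonsingular traces. Assume that the traces of $S_0,\dots,S_r$ meet transversally and only two at a time, and that at those points on $S$ the divisor $D$ has the general form of Definition 2.1.

For each such point $q$, let $\Gamma_q$ be the component of the double locus through it, and let $s_q$ be a positive integer. Put $D_0=\lambda D+b_0E$, with $\lambda>0$ and with all heights positive. Put $D_i=b_iE|_{S_i}$, with $b_i>0$, for $i>0$. Define
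$$M_i=\mathcal O_{S_i}\Big(D_i+\sum_{q\in S_i}\pm s_q\Gamma_q\Big),$$
where at $q\in S_i\cap S_j$, $i<j$, the sign is $-$ on $S_i$ and $+$ on $S_j$.

**Lemma 5.2.** There is $n_0$, depending only on $(S,D)$, with the following property. Let $n\ge n_0$. Suppose that at each $q\in S_i\cap S_j$, $i<j$, the quotient of the equations of $D_i$ and $D_j$ is $\mu_q^{s_q}$ for a monomial $\mu_q$ in $e,\zeta$. Suppose that $\mu_q$ is divisible by $e^n$, and, when $i=0$, by $e^n$ times the equation of $D$.

Then there is an adapted pair $(S',D')$ such that, modulo $e^n$, we have $S'=\bigcup S_i$ and $\mathcal O(D')|_{S_i}\cong M_i$. If all the $M_i$ are trivial and $n\ge\deg S'$, then $D'$ can be taken principal.

*Proof.* Let $F_i$ be the equation of $S_i$, of degree $d_i$, and let $\mathcal J$ be the ideal of $D$ in $\mathcal X$. We take an equation $F$ of the shape in Theorem 3.1, with $H_{ij}$ divisible by $e^n$ and $H_{0j}\in e^n\mathcal J$.

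Choose $n_0\geq1$ so that $H^1(S,\mathcal O(-D)(d_0+l))=0$ for $l\ge n_0$. For $i>0$ we have $H^1(S_i,\mathcal O(d_i+l))=0$ for all $l\geq0$. So the restrictions of the $H_{ij}$ to $S_i\cap S_j$ can be prescribed within these ideals, at every order in $e$. By Lemma 2.2 and successive approximation, we can make the smoothing parameters equal to $\gamma_q\mu_q$, for any given units $\gamma_q$ on $\Gamma_q$.

Near a point of $S$ other than the $q$, let $G$ be an equation of $D$. Then $(F,G)=(F_0,G)$, and we define $D'$ by $G^\lambda e^{b_0}$. At the corresponding points of $S_i$ we use $e^{b_i}$. At $q$, where $uv=\gamma_q\mu_q$, we use $e^{b_j}u^{s_q}$. These equations define an adapted pair.

At $q$ we have $e^{b_j}u^{s_q}=\gamma_q^{s_q}\,e^{b_j}\mu_q^{s_q}v^{-s_q}$. Hence, modulo $e^n$, the bundle $\mathcal O(D')$ is obtained by gluing the $M_i$ along the $\Gamma_q$, and the choice of $\gamma_q$ rescales the gluing by $\gamma_q^{\pm s_q}$. If the $M_i$ are trivial, we can therefore make $\mathcal O(D')$ trivial modulo $e^n$. Since $H^1(S'\cap E,\mathcal O(l))=0$ for $l\ge\deg S'$, a trivializing section lifts to all orders in $e$. It lifts to $S'$ by the theorem on formal functions. ∎

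A *section* of $S$ is a Cartier divisor that meets the trace in one reduced nonsingular point.

**Lemma 5.3.** Let $S$ have reduced trace $\Delta$. There is an integer $r_0$ with the following property. For any positive integers $s_1,\dots,s_{r_0}$, every line bundle on $S$ of degree zero on each component of $\Delta$ has the form $\mathcal O\big(\sum s_j(\Gamma_j^+-\Gamma_j^-)\big)$. Here the $\Gamma_j^\pm$ are disjoint sections, which can be taken to meet any given dense open subset of $\Delta$.

*Proof.* Make a list of components of $\Delta$, and choose a pair of general points $p_j^\pm$ on the $j$-th entry. Repeat each component so often that no nonzero section of $\omega_\Delta$ vanishes at all the points, even when two are omitted.

The map sending the points to $\sum s_j(p_j^+-p_j^-)$ then has surjective differential. So its image contains a dense open subset of the connected group $\operatorname{Pic}^0\Delta$. Every element of the group is a sum of two elements of that subset. After doubling the list, we thus obtain the restriction of our bundle to $\Delta$, at a point where the property of $\omega_\Delta$ still holds. The fibre through this point projects submersively onto any two coordinates, so we may take the points distinct.

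Lift the points to sections, one order in $\mathfrak n$ at a time. The discrepancy at each step lies in a sum of groups $H^1(\mathcal O_\Delta(l))$ with $l\ge0$. No nonzero section of $\omega_\Delta(-l)$ vanishes at all the points. So by duality the discrepancy is removed by moving the sections. Now pass to the limit. ∎

*Proof of Theorem 5.1.* We first make all degrees zero. Take $(S,D)$ from Theorem 4.1, with degrees $\rho_\Delta>0$ and total degree $\rho$. Let $\kappa$ be large, and let $S_1$ be a general hypersurface of degree $\kappa\rho$. It meets $\Delta$ in $\kappa\rho_\Delta-1+\nu_\Delta$ points, for some $\nu_\Delta\ge1$.

Put $b_1=\prod\nu_\Delta$, $\lambda=\kappa b_1$ and $b_0=0$. On $\Delta$, take $s_q=b_1$ at $\kappa\rho_\Delta-1$ of the points, and $s_q=b_1/\nu_\Delta$ at the others. Then the $s_q$ on $\Delta$ add up to $\lambda\rho_\Delta$, and all the $s_q$ add up to $b_1\deg S_1$. So $M_0$ and $M_1$ have degree zero on every component. Each $s_q$ divides $b_1$, and the hypothesis of Lemma 5.2 holds for $\kappa$ large. Thus we may assume that $D$ has degree zero on every component.

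Now let $r_0$ be as in Lemma 5.3. We add hypersurfaces $S_1,\dots,S_r$ of degrees $d_j\in\{1,2\}$, which we call lines and conics. First take at most two lines, to make the total degree divisible by $3$. Then take $r_0$ pairs, each a line followed by a conic. Put $N_j=\deg S+d_1+\dots+d_j$, so that $3\mid N_j$ whenever $S_j$ is a conic.

Let $\kappa$ be a large multiple of $6$, and put $s_j=\kappa^{r-j}$ and $\lambda=\kappa^r$. By Lemma 5.3,
$$\lambda D\sim\sum_{d_j=2}s_j(\Gamma_j^+-\Gamma_j^-).$$
Choose the lines general. Choose the conic $S_j$ to contain $\Gamma_j^\pm$, with trace general through their two points. This can be done order by order, since two points impose independent conditions on plane curves of degree at least $2$.

At the points where $S_j$ meets an earlier hypersurface take $s_q=2s_j$, except that $s_q=3s_j$ at $\Gamma_j^+$ and $s_q=s_j$ at $\Gamma_j^-$. Put
$$b_0=-\sum_{l>0}2s_ld_l,\qquad b_j=2s_jN_{j-1}-\sum_{l>j}2s_ld_l .$$
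Then $M_0$ is trivial, by the choice of the $\Gamma_j^\pm$. For $j>0$, the bundle $M_j$ has degree zero on a trace isomorphic to $\mathbb P^1$, so it is trivial too.

Where $S_j$ meets an earlier hypersurface, the difference of heights is congruent to $-2s_jN_j$ modulo $6s_j$. So it is divisible by $s_q$, and so is $\lambda m$. The quotients tend to infinity with $\kappa$, while $N_r$ stays fixed. Lemma 5.2 now gives a principal divisor. ∎

## 6. Applications

**Theorem 6.1 (Main Theorem).** Let $k$ be an algebraically closed field of characteristic zero. Let $C\subset\mathbb P^3_k$ be a nonsingular connected curve with finitely many quadrisecants, and let $I$ be its ideal in $A=k[\![x_0,\dots,x_3]\!]$. Then there are $F,G\in A$ with
$$I=\sqrt{(F,G)}.$$
They can be taken algebraic over the polynomial ring. For $k=\mathbb C$ they are then convergent, so the germ of the cone over $C$ is the zero fibre of a holomorphic map $(\mathbb C^4,0)\to(\mathbb C^2,0)$.

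*Proof.* Plane curves are complete intersections, so assume that $C$ is not planar. Suppose first that $k$ is uncountable, and take $(S,D)$ from Theorem 5.1. Let $F\in A$ be the equation of $S$. Since $H^1(\mathcal X,\mathcal O(-\deg S))=0$, the equation of $D$ lifts to an element $G\in A$. Both $F$ and $G$ vanish on $\ell$. Outside $\ell$, their common zero set is $Y\setminus\ell$. Hence $V(F,G)=Y$.

For arbitrary $k$, extend to an uncountable algebraically closed field $k'$. Let $f_1,\dots,f_n$ be homogeneous generators of $I$. For some exponent $l$, the polynomial system
$$F=\sum u_if_i,\qquad G=\sum v_if_i,\qquad f_i^{\,l}=y_iF+z_iG$$
has a solution in $k'[\![x_0,\dots,x_3]\!]$. By Artin approximation [Ar], it has a solution in the henselization of the local ring at the origin, and so on a pointed étale neighbourhood of the origin. These data are defined over a finitely generated $k$-algebra. Specializing at a closed point gives a solution in algebraic power series over $k$. ∎

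**Corollary 6.2.** Let $C$ be any nonsingular connected projective curve of genus $g$, and let $\mathcal L$ be a line bundle of degree at least $2g+3$. Embed $C$ in $\mathbb P^3$ by four general sections of $\mathcal L$. Then the cone over $C$ is defined by two power series. In particular this holds for the general rational curve of every degree.

*Proof.* Any four distinct points impose independent conditions on $\mathcal L$. The $4\times4$ matrices of rank at most $2$ have codimension $4$, and $C^4$ has dimension $4$. So the general embedding has finitely many quadrisecants. ∎

**Corollary 6.3.** For $C$ as in Theorem 6.1, we have $H^2_I(A)\cong A_{FG}/(A_F+A_G)$. In the terminology of [HP2], this module has codepth two and is quasi-cyclic, that is, an increasing union of cyclic submodules.

*Proof.* The first statement is the Čech computation of local cohomology. The classes of $(FG)^{-n}$ generate an increasing chain of submodules that exhausts the module. The sequence $F,G$ is coregular by Hellus's theorem in the form given in [HP2]. ∎

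**Remark 6.4.** In characteristic $p$, Frobenius gives positive results for affine curves (Cowsik and Nori [CN]) and for projective curves with a cuspidal projection (Hartshorne [H3], Ferrand [Fe], Moh [Mo]). In characteristic zero, the published constructions for projective curves concern special classes, such as the arithmetically Cohen–Macaulay monomial curves of Robbiano and Valla [RV]. For curves that are not linearly normal, the known results mostly restrict the possible homogeneous equations; see Jaffe [Ja] and, for rational quartics, Djaljapayan [Dj]. We know of no earlier construction of two equations, even formal ones, for a general rational curve of large degree in characteristic zero.

Several ideas in the proof have earlier sources. Projection from a point of the curve goes back to Kneser [Kn]. Assigning heights to the components of a degenerate fibre and matching orders at the nodes is familiar from limit linear series [EH] and twisted differentials [BCGGM]. The splitting of Laurent series in Theorem 3.1 is a form of Cartan's lemma.

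**Remark 6.5.** If a curve as in Theorem 6.1 is not the intersection of two surfaces in $\mathbb P^3$, this cannot be detected by an invariant that bounds the number of equations in the complete local ring at the vertex. A proof would have to use the grading, or some other global property of the equations.

The hypothesis on quadrisecants was used only to ensure that the singular points of $C'$ have two branches. Removing it would require a replacement for the local construction of Section 4 at points with three or more branches, which we have not found.
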